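\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\DD}{\mathbb D}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}\newcommand{\cW}{\mathcal W}
\newcommand{\f}{\varphi}\newcommand{\p}{\psi}\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}\newcommand{\lau}[1]{(\!(#1)\!)}
\DeclareMathOperator{\Sk}{Sk}\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\rem}{rem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
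\newtheorem*{thmB}{Theorem B}

\title{Mirror duality for non-Archimedean Calabi--Yau metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To any maximal degeneration of polarized Calabi--Yau manifolds we attach a mirror Calabi--Yau variety with canonical singularities, and we prove that the solutions to the non-Archimedean Monge--Amp\`ere equation on the two sides are Legendre transforms of each other. The two essential skeleta thus carry isometric Hessian metrics and dual integral affine structures on open sets of full measure. We also identify tropical theta functions with points of the mirror skeleton, and prove theta reciprocity. No toric assumption is made.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The aim of this article is to show that the non-Archimedean Calabi--Yau metric of a maximal degeneration has a Legendre transform, and that this transform is the Calabi--Yau metric of a second variety.

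Non-Archimedean pluripotential theory, as developed in~\cite{BFJ15,BFJ16,BJ22}, is organized around the Monge--Amp\`ere equation on Berkovich spaces. One of its original motivations is the Strominger--Yau--Zaslow picture of mirror symmetry~\cite{SYZ}, in the limiting form proposed by Kontsevich--Soibelman~\cite{KS01,KS06} and Gross--Wilson~\cite{GW}. That picture has two halves. First, a maximally degenerating family of Calabi--Yau manifolds should be fibered in special Lagrangian tori, over a base that carries a solution to the real Monge--Amp\`ere equation. Second, the dual torus fibration, with the Legendre dual solution, should belong to a mirror family.

Away from a set of small volume, the first half is now a theorem of Y.~Li~\cite{Li23,Li26}, based on work of Blum--Liu~\cite{BL}. We address the second half.

\subsection*{The duality theorem}
Let $X$ be a smooth, geometrically connected projective variety of dimension $n\ge1$ over $K=\C\lau{t}$, with trivial canonical bundle, that comes from an algebraic family over a pointed curve. Let $L$ be an ample line bundle on this family. After a base change and a rescaling, we may and do assume that $X$ has semistable reduction and that $L$ is very ample. We suppose that $X$ is \emph{maximally degenerate}, i.e.\ that its essential skeleton
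$$A:=\Sk(X)\subset X^{\mathrm{an}}$$
has dimension $n$. The faces of $A$ have integral affine structures, which define a Lebesgue probability measure $\mu_A$. This measure is the limit of the Calabi--Yau volume forms~\cite{BJ17}. The \emph{Calabi--Yau metric} of $(X,L)$ is the continuous psh metric $\f$ on $L$, unique up to a constant, such that $\MA(\f)=\mu_A$~\cite{BFJ15,YZ}.

\begin{thmA}
There exists a geometrically integral projective variety $X^\vee$ of dimension $n$ over $\C\lau{q}$, with an ample $\Q$-line bundle $L^\vee$, such that:
\begin{itemize}
\item[(i)] $X^\vee$ has Gorenstein canonical singularities and trivial canonical bundle, and $B:=\Sk(X^\vee)$ has dimension $n$;
\item[(ii)] the equation $\MA(\f^\vee)=\mu_B$ has a continuous psh solution $\f^\vee$ on $L^\vee$, unique up to a constant;
\item[(iii)] there are open sets $A^\circ\subset A$ and $B^\circ\subset B$ of full measure on which $\f$ and $\f^\vee$ are smooth and strictly convex, with constant Hessian determinant;
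\item[(iv)] there is a diffeomorphism $T\colon A^\circ\to B^\circ$ such that locally, in suitable integral affine coordinates, $T=\nabla\f$ and $\f^\vee$ is the Legendre transform of $\f$, up to an affine function.
\end{itemize}
\end{thmA}

By (iv), $T$ is an isometry between the Hessian metrics. Together with these metrics, it identifies the lattice of integral tangent vectors of $B^\circ$ with the dual of that of $A^\circ$. The semi-flat Calabi--Yau manifolds attached to $X$ and $X^\vee$ are therefore dual torus bundles over the same base. By~\cite{Li26}, the first one describes the Ricci-flat metrics of the original family in the generic region.

\subsection*{Theta reciprocity}
Theorem~A comes from a global pairing between the two skeleta. Set $R_r:=H^0(X,rL)$. By~\cite{BL}, each $R_r$ has a basis that diagonalizes all the valuations $v_x$, $x\in A$. We call its elements \emph{theta functions}. We write $A(1/k)$ for the finite set of $x\in A$ such that $kv_x$ is $\Z$-valued, and similarly for $B$. On each side, sections are viewed as functions by dividing by powers of a fixed section of degree one.

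\begin{thmB}
We have $X^\vee=\Proj\bigoplus_kR^\vee_k$, where $R_k^\vee$ has a basis $(\theta_{k,x})$ indexed by $x\in A(1/k)$ for $k\ge1$, with structure constants in $\Z_{\ge0}[\![q]\!]$. Further, there is a continuous function $c\colon A\times B\to\R$ with the following properties:
\begin{itemize}
\item[(i)] each $v_p$, $p\in B$, is diagonal in this basis, and $v_p(\theta_{k,x})=k\,c(x,p)$;
\item[(ii)] each theta function $\vt\in R_r$, suitably normalized, satisfies $v_x(\vt)=r\,c(x,p)$ for a unique $p\in B(1/r)$ and all $x\in A$;
\item[(iii)] the points $p$ in \textup{(ii)} are distinct, and exhaust $B(1/r)$ up to $o(r^n)$ exceptions.
\end{itemize}
\end{thmB}

In particular, $r^{-1}v_x(\vt_p)=k^{-1}v_p(\theta_{k,x})$. Y.~Li showed that $\f$ solves an optimal transport problem between $A$ and an abstract measure space of tropical theta functions. He asked whether that space is the skeleton of the mirror with its Lebesgue measure, see~\cite[\S1]{Li26} and~\cite[\S6.3]{Li25}. Theorem~B shows that it is, for the mirror constructed here.

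\subsection*{Outline of the proof}
We view points of $A$ as contact orders of holomorphic discs in the affine cone over $X$, and we multiply two of them by letting the contact points collide. This only involves ordinary cycles, so the structure constants are nonnegative integers. Since zeros of holomorphic functions persist in a limit, every section of a multiple of $L$ defines a multiplicative filtration of the resulting ring $R^\vee$.

The central step is that this filtration is a \emph{valuation} when the section is a theta function. We then show that these valuations lie in $\Sk(X^\vee)$, and a degree argument shows that they are dense in it. The two Monge--Amp\`ere equations then become the two sides of one optimal transport problem.

\subsection*{Relation to other works}
The role of the Legendre transform in mirror symmetry goes back to Hitchin~\cite{Hit}. For certain toric hypersurfaces, optimal transport between the boundaries of dual polytopes was used in~\cite{HJMM,AH}. The examples of~\cite{AH} show that the linear cost function is not adequate in general. The cost function attached to a valuatively independent basis was introduced in~\cite{Li25,Li26}, and computed for Fermat cubics in~\cite{HK}. Our use of Okounkov bodies in \S\ref{sec:MA} follows~\cite{Li26}, where the partial regularity of $\f$ is proved by a different argument.

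Mirror rings with a basis indexed by rational points of a skeleton are due to Gross--Hacking--Keel~\cite{GHK} and Gross--Siebert~\cite{GS}. For affine log Calabi--Yau varieties they were built from naive disc counts in~\cite{KY,KWY}, and from loop spaces in~\cite{Bud}. The degeneration to a face ring and the convexity inequality of Theorem~\ref{thm:fusion}~(ii) are familiar features of such rings. Multiplying by collision is the fusion of Beilinson--Drinfeld~\cite{BD}; see also~\cite{BFN}. Theta reciprocity was conjectured for cluster varieties in~\cite{GHKK}, and established in that setting in~\cite{CMMM}.

We do not prove that $X^\vee$ is isomorphic to the Gross--Siebert mirror, nor that it converges in $q$. The statements about $X^\vee$ therefore concern its non-Archimedean metric, rather than Ricci-flat metrics on complex fibers.

\subsection*{Structure of the paper}
\begin{itemize}
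\item Section~\ref{sec:theta} recalls facts on skeleta and minimal models, and proves a connectedness property of theta functions.
\item Section~\ref{sec:fusion} constructs the ring $R^\vee$.
\item Section~\ref{sec:mirror} determines the skeleton of $X^\vee$, and proves Theorem~B.
\item Section~\ref{sec:MA} treats the Monge--Amp\`ere equations, and completes the proof of Theorem~A.
\end{itemize}

\subsection*{Notation and conventions}
\begin{itemize}
\item Valuations on a graded algebra are evaluated on homogeneous elements, and extend the valuation $\ord$ of the ground field. Such a valuation $v$ is \emph{diagonal} in a basis $(e_j)$ if $v(\sum h_je_j)=\min_j(\ord h_j+v(e_j))$. A term that achieves the minimum is a \emph{leading term}.
\item Monge--Amp\`ere measures are normalized to have mass one. The measure $\mu_A$ is the limit of the uniform probability measures on $A(1/k)$ for sufficiently divisible $k$, and likewise for $\mu_B$.
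\item Models of $X$ are projective over a neighborhood of the base point in the curve. A section of $rL$ is \emph{algebraic} if it is defined over the function field of the curve. Such sections are dense in $R_r$.
\end{itemize}

\section{Skeleta and theta functions}\label{sec:theta}
In this section we collect what is needed about $X$. The main new point is Proposition~\ref{prop:connected}.

\subsection{Theta functions}
Fix a point $x_0\in A(1)$ and a nonzero algebraic section $s_0\in R_1$. For $0\ne g\in R_r$ with $r\ge1$, set
$$v_x(g):=v_x(g/s_0^r),\qquad \p_g(x):=r^{-1}v_x(g).$$
The skeleton $A$ is a union of unimodular simplices in the dual complex of a semistable model. Subdivide these into rational polytopes, called \emph{cells}, on which the valuation of $s_0$ in a local trivialization is affine. On each $n$-dimensional cell, $\p_g$ is concave and piecewise affine, with slopes in $r^{-1}\Z^n$. Its Lipschitz constant is bounded independently of $g$ and $r$~\cite[Theorem~6.1]{BFJ16}.

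A point of an $n$-simplex is \emph{generic} if its coordinates and $1$ are linearly independent over $\Q$. The residue field of $v_x$ is then $\C$.

\begin{thm}[Blum--Liu~\cite{BL}]\label{thm:BL}
Each $R_r$ has a basis in which all the valuations $v_x$, $x\in A$, are diagonal.
\end{thm}

We fix such bases, and call their elements theta functions. A small perturbation makes them algebraic, and we normalize them by $v_{x_0}(\vt)=0$. Let
$$\cP:=\overline{\{\p_g+\gamma\mid g\ne0,\ \gamma\in\R\}},\qquad B:=\overline{\{\p_\vt\}},$$
the closures being taken in $C^0(A)$. Thus $B$ is compact. It will be identified with $\Sk(X^\vee)$ in Theorem~\ref{thm:skeleton}. We write $c_p=c(\cdot,p)$ for the function given by $p\in B$, and $p_\vt\in B$ for the point given by $\vt$.

\begin{lem}\label{lem:P}
The following properties hold:
\begin{itemize}
\item[(i)] $\cP$ is convex, stable under minima, and compact modulo constants, and the differences of its elements separate the points of $A$;
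\item[(ii)] for $\p\in\cP$ and $x\in A$, there exist $p\in B$ and $\gamma\in\R$ such that $c_p+\gamma\ge\p$, with equality at $x$;
\item[(iii)] if $x$ is generic, the values $v_x(\vt)$ of the theta functions of a given degree are distinct modulo $\Z$.
\end{itemize}
\end{lem}
\begin{proof}
Products of sections give convexity, and general linear combinations give minima. Compactness is the Lipschitz bound. Ratios of sections give all rational functions, and hence separate points. For $\p=\p_g$, we get (ii) from a leading term of $g$ at $x$, and the general case follows by compactness. Finally, if $v_x(\vt)=v_x(t^j\vt')$ and the residue field is $\C$, some combination $\vt-\lambda t^j\vt'$ has larger value, which forces $\vt=\vt'$.
\end{proof}

Consider a graded algebra with a homogeneous basis, whose piece of degree $r$ has dimension $O(r^n)$. We call a subset of the basis \emph{thin} if it has $o(m^{n+1})$ elements of degree at most $m$.

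\begin{lem}\label{lem:thin}
Two distinct valuations $v,v'$ that are diagonal in the basis agree only on a thin subset of it.
\end{lem}
\begin{proof}
We may assume $v(s)<v'(s)$ for some $s$ of degree $r_0$. Let $e_r$ (resp.\ $e'_r$) be the number of basis elements of degree $r$ on which $v\le v'$ (resp.\ $v<v'$). On the span $E$ of the former we have $v\le v'$, and hence $v<v'$ on $sE\setminus\{0\}$. Thus $sE$ meets trivially the span of the basis elements with $v\ge v'$, so that $e_r\le e'_{r+r_0}$. This gives $\sum_{r\le m}(e_r-e_r')=O(m^n)$.
\end{proof}

\subsection{Minimal models}
Let $\Omega$ be a volume form on $X$, scaled so that $\omega_0:=\Omega\wedge dt/t$ has log discrepancy zero along $A$. We call a model $\cX$, with reduced special fiber $D$, \emph{good} if $(\cX,D)$ is dlt, $\omega_0$ generates $K_\cX+D$, and the components of $D$ are $\Q$-Cartier. We use the following known facts about good models.
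\begin{itemize}
\item[(M1)] The dual complex of $D$ triangulates $A$~\cite{NX}.
\item[(M2)] Each stratum of $D$ contains a $0$-stratum. If $f$ is a projective morphism from $\cX$ with connected fibers, over the base curve, then two $0$-strata in a fiber of $f$ are joined by a chain of $1$-strata in that fiber~\cite[Theorem~4.40]{Kol13}.
\item[(M3)] Each $1$-stratum is a copy of $\mathbb P^1$ containing two $0$-strata, and $(\cX,D)$ is snc along it~\cite[Theorem~4.5]{NXY}. The residues of $\omega_0$ orient $A$, so that $H_n(A,\Z)\ne0$.
\item[(M4)] The link of each simplex has no reduced rational cohomology below its dimension~\cite[Theorem~2]{KX}.
\end{itemize}
If $\cL$ is a semiample $\Q$-line bundle on $\cX$ that extends $L$, we set
$$\p_\cL:=\min\{\p_g\mid 0\ne g\in H^0(\cX,r\cL)\}\in\cP,$$
with $r$ sufficiently divisible. We call $\p_\cL$ \emph{ample} if $\cX$ is good and $\cL$ is ample.

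\begin{lem}\label{lem:model}
For each nonzero algebraic $g\in R_r$, there is a good model $\cX$ such that $L$ has an ample extension to $\cX$, and the closure $H$ of $\operatorname{div}g$ is $\Q$-Cartier, semiample, and contains no stratum. In particular, ample functions are dense in $\cP$.
\end{lem}
\begin{proof}
Choose an snc model $(\cY,D)$ on which $L$ has an ample extension $H_0$, and on which $H$ contains no stratum. The last condition is achieved by toroidal blowups. Set $H_1:=H_0+\sum e_iD_i$, with small $e_i\in\R$ that, together with $1$, are linearly independent over $\Q$.

For $0<\e\ll1$, the pair $(\cY,D+\e H)$ is dlt, and it becomes klt with big boundary after subtracting a small multiple of the fiber. By~\cite{BCHM}, the MMP with scaling of $H_1$ ends with a $\Q$-factorial dlt model $\cX'$. Write $K_\cY+D\sim\sum a_iD_i$ using $\omega_0$. The right-hand side is effective and does not contain the whole fiber, so it equals its negative part. For $\e$ small, the $D_i$ with $a_i>0$ thus lie in the negative part of $K_\cY+D+\e H$, and are contracted. Hence $\cX'$ is good, $H$ contains no stratum, and $H+\eta H_1$ is nef for $0\le\eta\ll1$.

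For small $\eta>0$, this divisor defines a birational contraction $f\colon\cX'\to\cX$. A contracted curve has degree zero on $H$ and $H_1$, hence on $H_0$ and on each $D_i$. By the basepoint free theorem, all these divisors descend to $\cX$. A $0$-stratum is an isolated point of an intersection of some $D_i$, and is therefore a fiber of $f$. So $f$ is an isomorphism near each $0$-stratum, and $\cX$ is good by (M2). A rational perturbation of $H+\eta H_1$, rescaled, is an ample extension $\cL$ of $L$, while $H$ is semiample by the basepoint free theorem.

Finally, $\p_g=\p_{H/r}$ is the limit of the ample functions $(1-s)\p_g+s\p_\cL$ as $s\to0$ in $\Q_{>0}$.
\end{proof}

\subsection{A connectedness property}

\begin{prop}\label{prop:connected}
In Lemma~\ref{lem:model}, assume that $g$ is a theta function. Then any two $0$-strata of $D$ are joined by a chain of $1$-strata disjoint from $H$.
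\end{prop}
\begin{proof}
Let $f$ be the contraction defined by $H$. A $1$-stratum contracted by $f$ is disjoint from $H$. By (M2), it is thus enough to show that any two $0$-strata $z,z'$ have the same image.

Otherwise, some rational function $h$, regular outside $H$, has $h(z)\ne h(z')$. The form $h\omega_0$ defines a class in $H^{n+1}(U,\C)$, where $U$ is the smooth locus of $\cX\setminus(D\cup H)$. Integration over the small torus around a $0$-stratum factors through the top weight quotient of this group, which has type $(n+1,n+1)$. By~\cite{Del}, there is thus a logarithmic form $h_1\omega_0$ on $U$ with the same residues as $h\omega_0$ at all $0$-strata. Then $h_1\in H^0(\cX,\mathcal O(H))$ and $h_1(z)\ne h_1(z')$.

Now $h_1g\in R_r$ satisfies $v_x(h_1g)\ge v_x(g)$ on $A$. Let $\lambda\in K$ be the coefficient of $g$ in the theta expansion of $h_1g$, so that $\ord\lambda\ge0$. At a generic point $x$, all other terms have value larger than $v_x(g)$, by Lemma~\ref{lem:P}~(iii). Hence $v_x(h_1-\lambda)>0$. Taking $x$ in the simplices of $z$ and $z'$ gives $h_1(z)=\lambda(0)=h_1(z')$, a contradiction.
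\end{proof}

\section{The fusion product}\label{sec:fusion}
We now construct the ring $R^\vee$. Theta functions play no role in this section.

\subsection{Statement}
Let $Y^\circ$ be the complement of the zero section in the total space of $L^{-1}$, over a small punctured disc $0<|t|<t_0$. It is a manifold of dimension $n+2$, with a volume form $\omega:=\omega_0\wedge dw/w$, where $w$ is any fiber coordinate. Sections of $rL$ are functions on $Y^\circ$.

A \emph{label} is a triple $a=(k,x,d)$ with $k\ge1$, $x\in A(1/k)$ and $d\in\Z$. It defines a $\Z$-valued, $\C^*$-invariant valuation on $Y^\circ$, with
$$a(t)=k,\qquad a(g)=kv_x(g)+rd\quad\text{for }g\in R_r.$$
Using $s_0$ as a fiber coordinate, one sees that the log discrepancy $\ld$ of $\omega$ is nonnegative over the disc $|t|<t_0$. One also sees that labels are exactly the $\Z$-valued divisorial valuations $v$ with $v(t)>0$ and $\ld(v)=0$. For $\p\in\cP$, we set $\p(a):=k\p(x)+d$.

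Let $\sigma$ be an $n$-simplex of a good model. The labels \emph{over} $\sigma$, i.e.\ with $x\in\sigma$, are monomial with integer weights in $w$ and the local equations $u_j$ of the components of $D$. Adding weights defines the sum $a+a'$ of two labels over $\sigma$.

\begin{thm}\label{thm:fusion}
There exist integers $N(a,a';a'')\ge0$ with the following properties.
\begin{itemize}
\item[(i)] Set $\theta_{(k,x,d)}:=q^d\theta_{k,x}$. The rule $\theta_a\theta_{a'}=\sum N(a,a';a'')\,\theta_{a''}$ defines a commutative, associative graded $\C\lau{q}$-algebra
$$R^\vee=\C\lau{q}\oplus\bigoplus_{k\ge1}\bigoplus_{x\in A(1/k)}\C\lau{q}\,\theta_{k,x}.$$
\item[(ii)] If $N(a,a';a'')>0$, then $\p(a'')\ge\p(a)+\p(a')$ for all $\p\in\cP$.
\end{itemize}
Call a triple \emph{$\p$-tight} if $N>0$ and equality holds in \textup{(ii)}. On any good model, we further have:
\begin{itemize}
\item[(iii)] if $a,a'$ lie over the same simplex, then $N(a,a';a+a')>0$;
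\item[(iv)] if $\sigma_\pm$ are the simplices of the two $0$-strata on a $1$-stratum $C$, and $a$ lies over $\sigma_-$, then there are $a',a''$ over $\sigma_+$ such that $(a,a';a'')$ is $\p_g$-tight whenever the closure of $\operatorname{div}g$ misses $C$;
\item[(v)] if $\cL$ is ample, the $\p_\cL$-tight triples are exactly those of \textup{(iii)}, and they have $N=1$.
\end{itemize}
\end{thm}

Taking $\p=\p_{s_0}=0$ in (ii) shows that the structure constants lie in $\Z_{\ge0}[\![q]\!]$.

\subsection{Spaces of discs}
Choose $n+1$ algebraic sections of $L$ without common zeros on $X$. Together with $t$, they define a map $\pi\colon Y^\circ\to\C^{n+2}$. Let $Y$ be the normalization of $\{|t|<t_0\}\times\C^{n+1}$ in $Y^\circ$, so that $\pi$ extends to a finite map on $Y$. Choose a function $\delta$ on the target, divisible by $t$ and homogeneous of positive degree in the other variables, such that $\pi$ is \'etale where $\delta\ne0$. Fix a $\C^*$-equivariant log resolution $\widetilde Y\to Y$ of $\{\delta=0\}$.

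Let $y\colon(\C,b)\to Y$ be a germ with $\delta(y)\not\equiv0$, and lift it to $\widetilde Y$. Its contact orders with the components of $\{\delta=0\}$ define a monomial valuation, the \emph{type} of $y$ at $b$. We call the type \emph{ordinary} if it is $\ord_E$ for a prime divisor $E\subset Y^\circ$.

Every label centered on $Y$ is a type, and every label is centered on $Y$ once $d$ is large enough. The jets of germs of type $a$ in $\widetilde Y$ form a connected manifold. A general such germ satisfies $\ord_bh(y)=a(h)$ for all $h$ in any given finite set. For a suitable finite set of homogeneous $h$, these equalities conversely force the type to be $a$.

Let $\DD\subset\C$ be a closed disc, with coordinate $\tau$. Let $V_m$ be the space of polynomial maps $\C\to\C^{n+2}$ of degree less than $m$. Let $\cW_m$ be the set of holomorphic maps $y\colon\DD\to Y$ such that $\pi(y)\in V_m$ and $\delta(y)\ne0$ on $\partial\DD$. Near $\partial\DD$, the lift $y$ deforms uniquely with $\pi(y)$, and it extends to $\DD$ iff its negative Laurent coefficients vanish. Hence $\cW_m$ is a reduced analytic space, locally embedded in $V_m$.

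Fix a large integer $M$, depending only on $\pi$ and $\widetilde Y$. Suppose that $\delta(z_0)$ vanishes to order $e$ at $b$, where $z_0$ is a holomorphic germ with values in $\C^{n+2}$. For $z$ close to $z_0$, let $P_z$ be the monic polynomial of degree $e$ whose roots are the zeros of $\delta(z)$ near $b$. Let $\rem_b(z)\in V_{Me}$ be the remainder of $z$ modulo $P_z^M$.

\begin{lem}\label{lem:local}
The following properties hold.
\begin{itemize}
\item[(i)] On a small disc around $b$, the lifts to $Y$ of $z$ and of $\rem_b(z)$ correspond bijectively, continuously in $z$. Corresponding lifts have the same types at the same points.
\item[(ii)] Let $y_0\in\cW_m$, and let $b_j$ be the zeros of $\delta(y_0)$, of orders $e_j$. If $m\ge M\sum e_j$, the maps $\rem_{b_j}$ identify the germ of $\cW_m$ at $y_0$ with the product of a manifold and of germs of the spaces $\cW_{Me_j}$, taken on small discs around the $b_j$.
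\end{itemize}
\end{lem}
\begin{proof}
Write $\rem_b(z)=z+P_z^Mh$. On a small disc, $\delta(z+\lambda P_z^Mh)/\delta(z)$ is a unit for $0\le\lambda\le1$. Away from the roots of $P_z$, lifts are therefore transported along this homotopy by the covering $\pi$. They extend across the roots because $\pi$ is finite.

For some $c_0$, the coordinate vector fields multiplied by $\delta^{c_0}$ lift to $Y$. Corresponding lifts are thus congruent modulo $P_z^{M-c_0}$. As $\widetilde Y$ is the blowup of an ideal that contains a power of $\delta$, they have the same types when $M$ is large. This proves (i).

For (ii), let $z_j\in V_{Me_j}$ be close to $\rem_{b_j}(\pi(y_0))$. Near $\pi(y_0)$, the conditions $\rem_{b_j}(z)=z_j$ are equivalent to $z\equiv z_j$ modulo $P_{z_j}^M$. By the Chinese remainder theorem, they define an affine space of constant dimension that depends holomorphically on the $z_j$. So $(\rem_{b_j})_j$ is a submersion on $V_m$, and we conclude by (i).
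\end{proof}

We always take $m$ as in (ii). The proof also allows a different degree bound for each component of $z$.

Let $J$ be the Jacobian of $\pi$ with respect to $\omega$. Denote by $d_0$ the locally constant function on $\cW_m$ given by $\dim V_m$ minus the winding number of $J(y)$ on $\partial\DD$.

\begin{lem}\label{lem:dim}
The locus of $y\in\cW_m$ such that $\delta(y)$ has exactly $h$ distinct zeros, of given types $v_1,\dots,v_h$, has pure dimension $d_0+\sum_j(1-\ld(v_j))$.
\end{lem}
\begin{proof}
Consider a type $v$, with contact orders $\alpha_i$ along the components $E_i$ of $\{\delta=0\}\subset\widetilde Y$. Jets of type $v$ at a fixed point form a submanifold of codimension $\sum\alpha_i$ among the jets of $\widetilde Y$. By the change of variables lemma~\cite[Lemma~3.4]{DL}, whose proof is local on the source, the map to the jets of $\C^{n+2}$ has fibers of dimension $\sum\alpha_i\ord_{E_i}K_{\widetilde Y/\C^{n+2}}$. The image thus has pure codimension $v(J)+\ld(v)$. The conditions at distinct points are independent, and each point moves in one parameter. Finally, $\sum v_j(J)$ is the winding number of $J(y)$.
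\end{proof}

\subsection{Collisions}
Let $a_1,\dots,a_\ell$ be labels centered on $Y$. Consider the pairs $(y,s)\in\cW_m\times\DD^\ell$ such that the $s_i$ are distinct, $y$ has type $a_i$ at $s_i$, and all other zeros of $\delta(y)$ are ordinary. These conditions are constructible, so the closure $Z(a_1,\dots,a_\ell)$ of this set is analytic. By Lemma~\ref{lem:dim}, it has pure dimension $d_0+\ell$. By Lemma~\ref{lem:local}, its germ at any point is the product of a manifold and of germs of the same kind, one for each zero of $\delta(y)$.

The last fact is what excludes base points created by rational curves away from a collision.

\begin{prop}\label{prop:collision}
There exist integers $N(a_1,a_2;a)\ge0$ such that, for all $a_3,\dots,a_\ell$, the divisor of $s_1-s_2$ on $Z(a_1,\dots,a_\ell)$ is
$$\sum_aN(a_1,a_2;a)\,[Z(a,a_3,\dots,a_\ell)].$$
\end{prop}
\begin{proof}
Let $W$ be a component of this divisor. Take a general point $(y,s)\in W$, so that the number and the types of the zeros of $\delta(y)$ are constant on $W$ near it. In the product decomposition at this point, $s_1-s_2$ only depends on the factor attached to the zero $s_1=s_2$. Hence $W$ dominates a component of each other factor. Each other zero is therefore ordinary and unmarked, or carries a single marked point $s_i$ and has type $a_i$.

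Suppose that the zero $s_1=s_2$ carries $\ell'\ge2$ marked points and has type $v$. Its factor has dimension $d_0+\ell'$, where $d_0$ now refers to that factor. By Lemma~\ref{lem:dim},
$$d_0+\ell'-1\le d_0+1-\ld(v).$$
Thus $\ell'=2$ and $\ld(v)=0$. So $v$ is a label, and $W$ is a component of $Z(v,a_3,\dots,a_\ell)$.

Define $N(a_1,a_2;a)$ as the multiplicity of $s_1-s_2$ on $Z(a_1,a_2)$ at a general germ of type $a$. It is well defined because these germs form a connected family, and it does not depend on $m$ or $\DD$, by Lemma~\ref{lem:local}. The product decomposition gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fusion}~(i) and (ii)]
Suppose $N(a,a';a'')>0$. A general germ $y$ of type $a''$ is then a limit of discs with two nearby points of types $a$ and $a'$. Counting the zeros of $t(y)$ gives $a''(t)=a(t)+a'(t)$. For $g\in R_r$ algebraic, $t^jg$ is holomorphic on $Y$ for $j\gg0$, and Hurwitz's theorem gives $a''(g)\ge a(g)+a'(g)$. This yields (ii), by density.

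Scaling $y$ by $\tau-s_1$, through the $\C^*$-action, raises by one the entry $d$ of a general germ at $s_1$. It identifies $Z(a,a')$ with the space attached to the shifted label and $a'$, for shifted degree bounds. Thus $N$ is unchanged when $a$ and $a''$ are shifted simultaneously. This extends $N$ to all labels, and makes the product $\C\lau{q}$-bilinear.

Commutativity is clear. For associativity, intersect $Z(a_1,a_2,a_3)$ with the Cartier divisors $s_1=s_2$ and $s_2=s_3$. By Proposition~\ref{prop:collision}, the intersections are proper, so they can be taken in either order. The coefficient of $[Z(a)]$ is that of $\theta_a$ in $(\theta_{a_1}\theta_{a_2})\theta_{a_3}$ for one order, and in $\theta_{a_1}(\theta_{a_2}\theta_{a_3})$ for the other.
\end{proof}

\subsection{Three local computations}
Consider a disc that has contact orders $a$ and $a'$ at two points, in snc charts of a good model, and lies in $Y^\circ$ elsewhere. Its germs can be perturbed into germs of types $a$ and $a'$ and ordinary germs. By Lemma~\ref{lem:local}, its remainder therefore lies in $Z(a,a')$.

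To prove $N(a,a';a'')>0$, it is thus enough to obtain an open set of germs of type $a''$ as limits of such discs, with the two points colliding. We can take the entries $d$ large, so that all discs map to $Y$. By the maximum principle, convergence on a circle is enough.

\begin{proof}[Proof of Theorem~\ref{thm:fusion}~(iii)]
Include $w$ among the coordinates $u_j$, and let $\alpha,\alpha'$ be the weights of $a,a'$. Use the discs $u_j=\tau^{\alpha_j}(\tau-s)^{\alpha'_j}e^{h_j(\tau)}$, with $h_j$ holomorphic, and let $s\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fusion}~(iv)]
Extend $L$ to a line bundle near $C$, and view $C$ in the zero section of its dual. By (M3), there are two coordinate systems adapted to $D$ and to the zero section,
$$(u_+,u_1,\dots,u_{n+1})\quad\text{and}\quad(u_-,u'_1,\dots,u'_{n+1}),$$
defined near the discs $\{|u_\pm|\le4\}\subset C$. We can arrange that
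$$u_-=u_+^{-1}e^{f_0},\qquad u_j'=u_ju_+^{\kappa_j}e^{f_j}$$
on the overlap, where $\kappa_j\in\Z$ and $f=(f_j)$ vanishes on $C$.

Let $(l;\beta)$ be the weights of $a$ in the second chart. If $l=0$, we conclude by (iii). Otherwise, let $a'$ have weights $(l;\alpha)$ in the first chart, with $\alpha$ so large that $\gamma_j:=\alpha_j+\beta_j+\kappa_jl\ge1$ for all $j$. Fix a small $\varrho>0$. For $|\tau|\ge\varrho|s|$, define a map by
$$u_-=\varrho^l\tau^{-l}(\tau-s)^le^{h_0^{\mathrm{out}}},\qquad
u_j'=\tau^{\alpha_j+\kappa_jl}(\tau-s)^{\beta_j}e^{h_j^{\mathrm{out}}}.$$
For $|\tau|\le\varrho|s|$, define a map by the same formulas for $u_+^{-1}$ and $u_ju_+^{\kappa_j}$, with $h^{\mathrm{in}}$ in place of $h^{\mathrm{out}}$.

The two maps glue iff $h^{\mathrm{out}}=h^{\mathrm{in}}+F$ on the circle $|\tau|=\varrho|s|$, where $F$ is the value of $f$ on the inner map. On that circle, $|u_+|$ is close to $1$ and $u_j=O(|s|)$. In a H\"older norm in the variable $\tau/s$, both $F$ and its Lipschitz constant with respect to $h^{\mathrm{in}}$ are thus $O(|s|)$. Split $F=F_{\ge0}+F_{<0}$ according to powers of $\tau$. For any small holomorphic $h(\tau)$, the contraction principle solves
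$$h^{\mathrm{in}}=h-F_{\ge0},\qquad h^{\mathrm{out}}=h+F_{<0}.$$
We obtain discs with contact orders $a'$ at $0$ and $a$ at $s$. As $s\to0$, they converge on a fixed circle to the germ $u_-=\varrho^le^{h_0}$, $u_j'=\tau^{\gamma_j}e^{h_j}$. So $N(a,a';a'')>0$ for the label $a''$ with weights $(0;\gamma)$, which lies over the common face.

If the closure of $\operatorname{div}g$ misses $C$, then $g$ has no zeros on these discs away from $0$ and $s$. The argument principle gives $a''(g)=a(g)+a'(g)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fusion}~(v)]
Write $\p=\p_\cL$. The triples in (iii) are tight, since $\p(a)$ is linear in the weights.

Conversely, let $(a,a';a'')$ be tight. Take sections $g_i$ of $r\cL$ that embed $\cX$, with $a''(g_0)=r\p(a'')$. Near a general germ of type $a''$, each $g_i(y)$ is divisible on $Z(a,a')$ by
$$(\tau-s_1)^{r\p(a)}(\tau-s_2)^{r\p(a')}.$$
By tightness, the quotient is a unit for $i=0$. So these discs lie in $Y^\circ$ away from $s_1$ and $s_2$, and they define a holomorphic family of maps to $\cX$. This family takes values in an snc chart at a general point of the center of $a''$. In that chart, $w$ and the local equations of $D$ have the form $(\tau-s_1)^{\alpha_j}(\tau-s_2)^{\alpha'_j}\cdot\text{unit}$. Hence $a''=a+a'$ over a common simplex.

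Now work in $\cW_{Me}$, where $e=a''(\delta)$. Move $s_1$ in these expressions, keeping the units and the remaining coordinates fixed, and take remainders. This defines a holomorphic vector field on $Z(a,a')$ along which $s_1-s_2$ has derivative $1$. So $Z(a,a')$ is locally a product, with $s_1-s_2$ as a coordinate, and $N=1$.
\end{proof}

\section{The mirror and its skeleton}\label{sec:mirror}
In this section we prove Theorem~A~(i) and Theorem~B. For $\p\in\cP$, set
$$\nu_\p\Big(\sum_xh_x\theta_{k,x}\Big):=\min_x\,(\ord h_x+k\p(x)).$$
By Theorem~\ref{thm:fusion}~(ii), we have $\nu_\p(hh')\ge\nu_\p(h)+\nu_\p(h')$. For $p\in B$, we write $v_p:=\nu_{c_p}$.

\subsection{Theta functions as valuations}

\begin{thm}\label{thm:valuation}
For each $p\in B$, $v_p$ is a valuation on $R^\vee$. This remains true over any finite extension of $\C\lau{q}$.
\end{thm}

\begin{lem}\label{lem:tight}
Let $\p=\p_\vt$ for a theta function $\vt$. Then:
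\begin{itemize}
\item[(i)] any two labels $a,a'$ belong to a $\p$-tight triple $(a,a';a'')$;
\item[(ii)] if $\p'\in\cP$ satisfies $\p'\ge\p$, with equality at a generic point, then $\p'=\p$.
\end{itemize}
\end{lem}
\begin{proof}
Use the model of Lemma~\ref{lem:model}, and fix an $n$-simplex $\sigma$. By Proposition~\ref{prop:connected} and Theorem~\ref{thm:fusion}~(iv), each label $a$ starts a chain
\begin{equation}\label{equ:chain}
a=a_0,\ a_1,\ \dots,\ a_l
\end{equation}
such that $a_l$ lies over $\sigma$, and each $(a_{i-1},b_i;a_i)$ is tight for some $b_i$.

The associated graded ring of $\nu_\p$ is obtained by keeping only the tight triples. It is associative, with nonnegative structure constants. By~\eqref{equ:chain}, multiplying $\theta_a$ and $\theta_{a'}$ by suitable basis elements produces terms over $\sigma$. The product of two such terms is nonzero, by Theorem~\ref{thm:fusion}~(iii). As there are no cancellations, $\theta_a\theta_{a'}\ne0$ in this ring, which proves (i).

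For (ii), let $\sigma$ contain the generic point. The function $\p'-\p$ is concave and nonnegative on $\sigma$, and vanishes at an interior point, hence on all of $\sigma$. By Theorem~\ref{thm:fusion}~(ii), the numbers $\p'(a_i)-\p(a_i)\ge0$ are nondecreasing along~\eqref{equ:chain}. They end at $0$, so $\p'(a)=\p(a)$.
\end{proof}

\begin{lem}\label{lem:support}
For each nonempty open set $V\subset B$, the theta functions $\vt$ with $p_\vt\in V$ do not form a thin set.
\end{lem}
\begin{proof}
Let $B_0\subset B$ be the closed set of points all of whose neighborhoods have this property. Fix a theta function $\vt$ of degree $r$, a generic point $x$, and $m\ge1$. For each theta function $\vt'$, of any degree $r'$, take the theta function in the leading term of $\vt^{mr'}\vt'$ at $x$. By Lemma~\ref{lem:P}~(iii), these are distinct, so they do not form a thin set.

The corresponding points $p$ satisfy, for some $\gamma$ and a uniform constant $C$,
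$$c_p+\gamma\ge\p_\vt-C/m,\qquad c_p(x)+\gamma=\p_\vt(x).$$
These conditions define a compact subset of $B$, which must therefore meet $B_0$. Letting $m\to\infty$ and using Lemma~\ref{lem:tight}~(ii), we get $p_\vt\in B_0$. Thus $B_0=B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:valuation}]
Let $h,h'$ be nonzero and homogeneous. The set $V$ of $p\in B$ such that $v_p(hh')>v_p(h)+v_p(h')$ is open. If $h$ has two leading terms for $v_p$, then $p$ satisfies one of finitely many equations
$$c(x,p)=c(x',p)+\gamma,\qquad x\ne x'.$$
The same holds for $h'$. By Lemma~\ref{lem:thin}, applied to the valuations $v_x$ and $v_{x'}+\gamma\deg$ on $\bigoplus R_r$, each equation holds only for a thin set of theta functions.

If $V$ were nonempty, Lemma~\ref{lem:support} would thus give $p_\vt\in V$ at which both $h$ and $h'$ have a single leading term. By Lemma~\ref{lem:tight}~(i), the value of the product of these two terms is the sum of their values. All other products have larger value. This contradicts $p_\vt\in V$. The argument is unchanged over a finite extension.
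\end{proof}

\begin{cor}\label{cor:rigid}
If $c(\cdot,p)-c(\cdot,p')$ is constant on a nonempty open subset of $A$, then $p=p'$. If $c(x,\cdot)-c(x',\cdot)$ is constant on a nonempty open subset of $B$, then $x=x'$.
\end{cor}
\begin{proof}
Apply Lemma~\ref{lem:thin} to $R^\vee$ in the first case. In the second case, apply it to $\bigoplus R_r$, and use Lemma~\ref{lem:support}.
\end{proof}

\subsection{Degenerations to face rings}

\begin{prop}\label{prop:face}
The algebra $R^\vee$ is finitely generated. The variety $X^\vee:=\Proj R^\vee$ is geometrically integral, of dimension $n$, Gorenstein and slc, with trivial canonical bundle. If $\p\in\cP$ is ample, then $\nu_\p$ is the minimum of finitely many valuations that define points of $\Sk(X^\vee)$.
\end{prop}

Here $\Sk(X^\vee)$ is the set of valuations of the function field where the weight function of a volume form is minimal. It is the skeleton of the lc pair formed by the normalization and its conductor, see~\cite[\S2]{BL}. We do not know yet that it is compact.

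\begin{proof}
Write $\p=\p_\cL$, and pick $e$ such that $e\cL$ is a line bundle. The elements $q^{-k\p(x)}\theta_{k,x}$ span a graded algebra $\cR$ that is free over $\C[\![q^{1/e}]\!]$. By Theorem~\ref{thm:fusion}~(v), its special fiber is the face ring of the dual complex of $D$, each vertex having as degree its multiplicity in the fiber of $\cX$. Hence $\cR$ is finitely generated, and $\cX^\vee:=\Proj\cR$ is a flat projective model of the base change of $X^\vee$. Geometric integrality follows from Theorem~\ref{thm:valuation}.

The special fiber $\cX^\vee_0$ is a union of weighted projective spaces of dimension $n$, glued along their toric boundaries. It is nodal in codimension one by (M3). It is Cohen--Macaulay by (M4) and Reisner's criterion~\cite{Sta}. The invariant volume forms of the components, with signs given by the orientation of $A$, have opposite residues along the double locus. They generate the dualizing sheaf in codimension one, hence everywhere. Thus $\cX_0^\vee$ is Gorenstein and slc, with trivial canonical bundle.

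Since slc singularities are Du Bois, the cohomology of $\mathcal O_{\cX^\vee}$ is free and commutes with base change~\cite{KoKo,Kol23}. By duality, the generator lifts to a generator of the relative dualizing sheaf. By inversion of adjunction, $(\cX^\vee,\cX^\vee_0)$ is slc~\cite[Chapter~2]{Kol23}. So $X^\vee$ is slc, and the components of $\cX_0^\vee$ define points of its skeleton. As the face ring is reduced, $\nu_\p$ is the minimum of the corresponding valuations.
\end{proof}

We set $L^\vee:=\mathcal O(1)$, and use $\theta_{1,x_0}$ as the reference section. Note that $v_p(\theta_{1,x_0})=0$ for all $p\in B$.

\subsection{The skeleton of the mirror}

\begin{thm}\label{thm:skeleton}
The map $p\mapsto v_p$ is a homeomorphism from $B$ onto $\Sk(X^\vee)$. This skeleton has dimension $n$, and $X^\vee$ has canonical singularities.
\end{thm}

\begin{lem}\label{lem:retract}
There exist continuous maps $\iota\colon A\to B$ and $\rho\colon B\to A$ such that $\rho\circ\iota$ is homotopic to the identity.
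\end{lem}
\begin{proof}
Let $(\p_j)_{j\ge1}$ be a dense sequence among the elements of $\cP$ that vanish at $x_0$, and set $\p_*:=\sum2^{-j}\p_j\in\cP$. We claim that, for each $p\in B$, the function $c_p-\p_*$ has a unique minimum point $\rho(p)$. The map $\rho$ is then continuous.

Let $x_1,x_2$ be minimum points. There exist $x\in A$ and $\gamma\in\R$ such that
\begin{equation}\label{equ:mid}
2\p(x)+\gamma\ge\p(x_1)+\p(x_2)\quad\text{for all }\p\in\cP,
\end{equation}
with equality for $\p=c_p$. Indeed, for any two rational points $x_1,x_2$ we can use a leading term of $\theta_{k,x_1}\theta_{k,x_2}$ for the valuation $v_p$, and the general case follows by compactness.

Since $x_1$ and $x_2$ minimize $c_p-\p_*$, equality holds in~\eqref{equ:mid} for $\p_*$. It then holds for all $\p_j$, and so for all $\p\in\cP$. If $x_1\ne x_2$, we can pick $\p,\p'\in\cP$ with $\p<\p'$ at $x_1$ and $\p>\p'$ at $x_2$. Equality then fails for $\min\{\p,\p'\}\in\cP$. This proves the claim.

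Next, for $0<\e<1$, consider on $\cP$ the functional
$$F_\e(\p):=(1-\e)\min_A(\p-\p_*)-\e\log\int e^{-\p}\,d\mu_A.$$
It is increasing, commutes with adding constants, and is strictly concave modulo constants. For $x\in A$, the function $\p\mapsto\p(x)-F_\e(\p)$ thus has a unique minimizer $\iota_\e(x)$ in the compact convex set $\cP/\R$, and this minimizer depends continuously on $x$. By Lemma~\ref{lem:P}~(ii) and uniqueness, it lies in $B$.

Comparing with $\p_*$ shows that $p=\iota_\e(x)$ satisfies
$$(c_p-\p_*)(x)-\min_A(c_p-\p_*)=O(\e),$$
uniformly in $x$. By compactness and the claim, $\rho\circ\iota_\e$ converges uniformly to the identity as $\e\to0$. Since $A$ is a compact polyhedron, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:skeleton}]
The map $p\mapsto v_p$ is continuous and injective. To see that it takes values in $\Sk(X^\vee)$, which is closed among valuations, we may assume $p=p_\vt$. By Lemma~\ref{lem:model}, $c_p$ is a limit of ample functions $\p_s$ on a fixed model. Write $\nu_{\p_s}=\min_\sigma\nu_{s,\sigma}$ as in Proposition~\ref{prop:face}. Along a subnet, $\nu_{s,\sigma}$ converges to a semivaluation $\nu_\sigma$, and $v_p=\min_\sigma\nu_\sigma$.

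Then $v_p=\nu_\sigma$ for some $\sigma$. Otherwise, pick $h_\sigma$ with $\nu_\sigma(h_\sigma)>v_p(h_\sigma)$ for each $\sigma$. As $v_p$ is a valuation, every $\nu_\sigma$ exceeds $v_p$ on the product of the $h_\sigma$, a contradiction. Hence $B\subset\Sk(X^\vee)$.

Now $\Sk(X^\vee)$ is a polyhedral complex of dimension at most $n$, given by a minimal dlt model of the normalization with its conductor. The map $\rho$ extends to any small enough compact polyhedral neighborhood $Q$ of $B$. By Lemma~\ref{lem:retract} and (M3), $Q$ carries a nonzero $n$-cycle. In particular, the model has a $0$-stratum.

Property (M2) also holds for this model; the passage to a formal base is by approximation, as in~\cite[\S4.2]{NX}. Moreover, a $1$-stratum contains at most two $0$-strata. A nonzero $n$-cycle must therefore be supported on all the $n$-cells, and these cover the skeleton. So $Q=\Sk(X^\vee)$ for all such $Q$, and $B=\Sk(X^\vee)$.

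In particular, the skeleton is compact. A horizontal lc place would give an unbounded cell. Hence the conductor is empty and $X^\vee$ is klt. Being Gorenstein, it is canonical.
\end{proof}

\subsection{Integral points}
Let $x\in A$ be generic. Each $\p_g$ is affine near $x$, and its slope is that of the leading term of $g$. The closure $\Delta_x\subset\R^n$ of the set of these slopes is an Okounkov body of $L$. By Lemma~\ref{lem:P}~(iii), the theta functions of degree $r$ have distinct slopes in $r^{-1}\Z^n$. By~\cite[\S1]{KK}, we have
\begin{equation}\label{equ:okounkov}
\dim R_r=\vol(\Delta_x)\,r^n+o(r^n).
\end{equation}
Further, given a compact subset of the interior of $\Delta_x$, all its points in $r^{-1}\Z^n$ are slopes of theta functions of degree $r$, once $r$ is large.

\begin{lem}\label{lem:integral}
If $p\in B(1/r)$, then $c_p$ is affine near $x$, with slope in $\Delta_x\cap r^{-1}\Z^n$.
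\end{lem}
\begin{proof}
The function $f(k,ky):=rk\,c_p(y)$ is concave, homogeneous and Lipschitz on a cone around $e:=(1,x)$, and takes integer values on $\Z^{n+1}$. Let $\ell$ be a supporting linear form at $e$. For $u\in\Z^{n+1}$ close to $\R e$, we get $\operatorname{dist}(\ell(u),\Z)=O(\operatorname{dist}(u,\R e))$.

Since $\Z^{n+1}$ embeds densely in $\R^{n+1}/\R e$, the character $\ell\bmod\Z$ extends continuously to this vector space. So there is an integral linear form $\ell_0$ with $\ell_0(e)=f(e)$. The integer $f(u)-\ell_0(u)$ is small, hence zero, for all lattice points $u$ close to $\R_{>0}e$. These span a cone with $e$ in its interior, and concavity gives $f=\ell_0$ on that cone. Finally, the slope of $c_p$ is a limit of slopes of theta functions.
\end{proof}

\begin{proof}[Proof of Theorem~B]
The first assertion is Theorem~\ref{thm:fusion}, and (i) follows from Theorem~\ref{thm:skeleton}. If $\vt$ has degree $r$, then $r\,v_{p_\vt}(\theta_{k,x})=kv_x(\vt)\in\Z$, so $p_\vt\in B(1/r)$. This proves (ii).

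The points $p_\vt$ of degree $r$ are distinct, since their slopes are. By Lemma~\ref{lem:integral} and Corollary~\ref{cor:rigid}, the set $B(1/r)$ injects into $\Delta_x\cap r^{-1}\Z^n$. Now~\eqref{equ:okounkov} gives (iii).
\end{proof}

In particular, the points $p_\vt$ equidistribute to $\mu_B$, along sufficiently divisible degrees.

\section{Legendre duality and the Monge--Amp\`ere equation}\label{sec:MA}
The two varieties now play symmetric roles. Each has a basis that diagonalizes the valuations of its own skeleton and equidistributes in the other one. The function $c$ is concave in each variable on the cells of suitable subdivisions. We use this to complete the proof of Theorem~A.

\subsection{Duality of Calabi--Yau metrics}
Using the reference sections, we view metrics as functions, with $\log|g|=-v(g)$. For $\p\in C^0(A)$, set
$$\p^c(p):=\min_{x\in A}\,(c(x,p)-\p(x)),$$
and similarly for functions on $B$. By Lemma~\ref{lem:P}, we have $\p^{cc}=\p$ iff $\p\in\cP$. For $\p\in\cP$, define metrics on $L$ and $L^\vee$ by
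$$\f_\p:=\sup_{\vt}\Big(\frac{\log|\vt|}{\deg\vt}+\p^c(p_\vt)\Big),\qquad
\f^\vee_\p:=\sup_{k,x}\Big(\frac{\log|\theta_{k,x}|}{k}+\p(x)\Big).$$
They restrict to $-\p$ on $A$ and to $-\p^c$ on $B$.

\begin{lem}\label{lem:continuous}
The metrics $\f_\p$ and $\f_\p^\vee$ are continuous and psh.
\end{lem}
\begin{proof}
Both are $1$-Lipschitz functions of $\p$ for the sup-norm. By Lemma~\ref{lem:model}, we may thus assume that $\p=\p_\cL$ is ample. By Theorem~\ref{thm:BL}, $\f_\p$ is the supremum of the functions $r^{-1}\log|g|+\gamma$ that are at most $-\p$ on $A$. This is the model metric of $\cL$, since all components of $D$ lie in $A$. On the other side, $\f_\p^\vee$ is the model metric of $\mathcal O(1)$ on the model $\cX^\vee$ from the proof of Proposition~\ref{prop:face}.
\end{proof}

By Kantorovich duality~\cite[Theorem~5.10]{Vil}, the functional
$$\mathcal D(\p):=\int_A\p\,d\mu_A+\int_B\p^c\,d\mu_B$$
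achieves its maximum on $C^0(A)$ at some $\p\in\cP$, which we now fix. Further, there is a probability measure $\Pi$ on $A\times B$, with marginals $\mu_A$ and $\mu_B$, supported on the zero set $\Gamma$ of
$$G(x,p):=c(x,p)-\p(x)-\p^c(p)\ge0.$$

\begin{thm}\label{thm:dualMA}
We have $\MA(\f_\p)=\mu_A$ and $\MA(\f_\p^\vee)=\mu_B$.
\end{thm}
\begin{proof}
A continuous metric $\phi$ on $L$ defines sup-norms on the $R_r$, and hence norms on their determinants. By~\cite[\S9]{BE}, the limit
$$\vol(\phi):=-\lim_{r\to\infty}\frac{1}{r\dim R_r}\log\Big\|\bigwedge_{\deg\vt=r}\vt\Big\|_{r\phi}$$
exists up to the choice of a reference norm. For $\phi$ continuous and psh, its derivative in the direction of a continuous function $f$ is $\int f\MA(\phi)$~\cite[Theorem~A]{BGM}. Both results hold for any geometrically reduced projective scheme.

Taking the supremum over $A$ only gives a smaller norm. This norm is diagonal, with $\log\|\vt\|=-r\,(-\phi|_A)^c(p_\vt)$. For $\phi=\f_\p$, the two norms coincide. By equidistribution, the limit above thus exists as written, and
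$$\vol(\phi)-\int\phi\,d\mu_A\le\mathcal D(-\phi|_A)\le\mathcal D(\p),$$
with equality for $\phi=\f_\p$. Differentiating at this maximum gives $\MA(\f_\p)=\mu_A$. Since $\p^c$ maximizes the symmetric functional on $C^0(B)$, the same argument applies to $X^\vee$.
\end{proof}

With the uniqueness theorem of~\cite{YZ}, this proves Theorem~A~(ii). We can take $\f=\f_\p$ and $\f^\vee=\f^\vee_\p$.

\subsection{Local structure of the cost}
It remains to show that $c$ is bilinear near $\Pi$-almost every point. The next two results also hold with $A$ and $B$ exchanged, with the same proofs.

\begin{lem}\label{lem:affine}
Let $x$ be generic. Suppose that $c_p$ is differentiable at $x$, with gradient in the interior of $\Delta_x$. Then $x$ has a neighborhood $U$ on which $c_{p'}$ is affine for all $p'$ close to $p$.
\end{lem}
\begin{proof}
Choose finitely many theta functions $\vt_j$ such that the gradient is interior to the convex hull of their slopes. Let $U$ be a convex neighborhood of $x$ on which the $\p_{\vt_j}$ are affine. By density, we may assume $p'=p_\vt$.

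If $p'$ is close to $p$, the slope of $\vt$ is a rational convex combination of those of the $\vt_j$. It is thus the slope of a monomial $g$ in the $\vt_j$. By Corollary~\ref{cor:rigid}, the leading term of $g$ at $x$ defines the point $p'$. Hence $c_{p'}+\gamma\ge\p_g$ for some $\gamma$, with equality at $x$. As $c_{p'}$ is concave and $\p_g$ is affine on $U$, equality holds on $U$.
\end{proof}

\begin{prop}\label{prop:interior}
For almost every $x\in A$, the gradient $\nabla\p(x)$ lies in the interior of $\Delta_x$.
\end{prop}
\begin{proof}
We work in a cell. Let $E_C$ be the set of generic points $x$ such that $\p$ is differentiable at $x$ and
$$\p(x+h)\ge\p(x)+\langle\nabla\p(x),h\rangle-C|h|^2\quad\text{for }|h|\le1/C.$$
By Alexandrov's theorem, almost every point lies in some $E_C$. Fix $C$. The implicit constants below only depend on $C$ and on the fixed data.

Let $x\in E_C$ and $G(x,p)\le\e^2$, with $\e$ small. If $\xi$ is a supergradient of $c_p$ at $x$, then
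$$0\le G(x+h,p)\le\e^2+\langle\xi-\nabla\p(x),h\rangle+C|h|^2.$$
It follows that
\begin{equation}\label{equ:gradient}
|\xi-\nabla\p(x)|\lesssim\e,\qquad G(x+h,p)\lesssim\e^2+|h|^2.
\end{equation}
The theta functions of degree $r$ have distinct slopes in $r^{-1}\Z^n$, and equidistribute. We infer
\begin{equation}\label{equ:measure}
\mu_B\{p\mid G(x,p)<\e^2\}\lesssim\e^n.
\end{equation}

Suppose that the statement fails on a subset of $E_C$ of positive measure. Fix $\lambda\gg1$, and set $\eta:=\lambda^{-2}$. Since $\Delta_x$ is convex, covering the unit sphere by small balls yields a unit vector $e$ and a set $E\subset E_C$ of positive measure such that
\begin{equation}\label{equ:halfspace}
\langle\xi-\nabla\p(x),e\rangle\le\eta\,|\xi-\nabla\p(x)|\quad\text{for all }x\in E,\ \xi\in\Delta_x.
\end{equation}
Let $x\in E$ be a density point. Consider the segments $x+h+[-\lambda\e,0]\,e$, with $h\perp e$ and $|h|\le\e$. For $\e$ small, the complement of $E$ has relative measure less than $\eta$ in at least half of them.

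Take $y\in E$ in the first half of such a segment, and $p$ with $G(y,p)=0$. By~\eqref{equ:gradient}, $G(\cdot,p)\lesssim(\lambda\e)^2$ on the segment. We now bound its right derivative in the direction $e$, beyond $y$. At a point of $E$, the function $c_p$ has a supergradient that is a limit of slopes of theta functions. So the derivative is $\lesssim\eta\lambda\e$ there, by~\eqref{equ:gradient} and~\eqref{equ:halfspace}. At the other points it is $\lesssim\lambda\e$, by concavity of $c_p$ and $\p$, and because $y\in E_C$.

Integrating gives $G(\cdot,p)\lesssim\eta\lambda^2\e^2=\e^2$ beyond $y$. This part of the segment contains a point of $E$ within distance $2\e$ of $x$, and~\eqref{equ:gradient} yields $G(x,p)\lesssim\e^2$.

The points $y$ as above form a set of measure $\gtrsim\lambda\e^n$. Since $\Pi$ is supported on $\Gamma$, the same bound holds for the points $p$. For $\lambda$ large, this contradicts~\eqref{equ:measure}.
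\end{proof}

\subsection{Proof of Theorem A}
Parts (i) and (ii) have been proved. Denote by $\Gamma(x)\subset B$ and $\Gamma(p)\subset A$ the fibers of $\Gamma$, which are nonempty.

For almost every $x$ and all $p\in\Gamma(x)$, the function $c_p$ is differentiable at $x$ with gradient $\nabla\p(x)$, by~\eqref{equ:gradient}. By Proposition~\ref{prop:interior}, Lemma~\ref{lem:affine} applies, and Corollary~\ref{cor:rigid} then shows that $\Gamma(x)$ is a single point. By symmetry, $\Pi$-almost every $(x,p)$ has the following properties:
\begin{itemize}
\item $x$ and $p$ are generic, and $\nabla\p(x)$ is interior to $\Delta_x$;
\item $\Gamma(x)=\{p\}$ and $\Gamma(p)=\{x\}$;
\item $c$ is affine in each variable on a convex neighborhood $U\times V$ of $(x,p)$.
\end{itemize}

Fix such a point. The slope $\xi(p')$ of $c_{p'}$ on $U$ is an affine function of $p'\in V$, and it is injective by Corollary~\ref{cor:rigid}. It maps $V\cap B(1/r)$ into $r^{-1}\Z^n$, by Lemma~\ref{lem:integral}. Conversely, for $r$ large, each point of $r^{-1}\Z^n$ near $\xi(p)$ is the slope of a theta function of degree $r$. By Corollary~\ref{cor:rigid}, it comes from a point of $V\cap B(1/r)$. Hence $y:=-\xi$ is an integral affine chart of $B$. In this chart,
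$$G(x',y)=\f(x')+\f^\vee(y)+\ell(y)-\langle x',y\rangle,$$
with $\ell$ affine.

Choose a convex neighborhood $U'\subset U$ of $x$ such that $\Gamma(U')$ is relatively compact in $V$. On $U'$, the function $\f$ is then the Legendre transform of the convex function $\f^\vee+\ell$, and its subdifferential at $x'$ is $\Gamma(x')$. Since $\Gamma(p')$ is a single point for almost every $p'$, each compact set $F\subset U'$ satisfies
$$\mu_B(\partial\f(F))=\Pi(F\times B)=\mu_A(F).$$
So $\f$ is an Alexandrov solution of $\det D^2\f=\vol(B)/\vol(A)$ on $U'$.

As $\Gamma(p)=\{x\}$, the supporting plane of $\f$ at $x$ touches the graph only at $x$. Small sections of $\f$ at $x$ are thus relatively compact in $U'$. By the interior regularity theory~\cite{Caf}, $\f$ is smooth near $x$, with positive definite Hessian. Its Legendre transform $\f^\vee+\ell$ is then smooth near $p$, with the inverse Hessian.

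Let $\Gamma^\circ\subset\Gamma$ be the set of points that have a neighborhood $U\times V$ with the following two properties. First, $G$ has the above form in integral affine charts, with $\f$ and $\f^\vee$ smooth solutions of these equations. Second, both $\Gamma\cap(U\times B)$ and $\Gamma\cap(A\times V)$ equal the graph of a diffeomorphism $\nabla\f\colon U\to V$. The set $\Gamma^\circ$ is open in $\Gamma$, and we have shown that $\Pi(\Gamma^\circ)=1$. Its projections $A^\circ$ and $B^\circ$ are open and of full measure, and it is the graph of the required map $T$. \qed

\begin{thebibliography}{CMMM}
\bibitem[AH]{AH} R.~Andreasson, J.~Hultgren. \emph{Solvability of Monge--Amp\`ere equations and tropical affine structures on reflexive polytopes}. arXiv:2303.05276.
\bibitem[BD]{BD} A.~Beilinson, V.~Drinfeld. \emph{Chiral algebras}. Amer. Math. Soc., 2004.
\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan. \emph{Existence of minimal models for varieties of log general type}. J. Amer. Math. Soc. 23 (2010).
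\bibitem[BL]{BL} H.~Blum, Y.~Liu. \emph{Valuative independence for Calabi--Yau varieties}. arXiv:2604.27890.
\bibitem[BE]{BE} S.~Boucksom, D.~Eriksson. \emph{Spaces of norms, determinant of cohomology and Fekete points in non-Archimedean geometry}. Adv. Math. 378 (2021).
\bibitem[BFJ15]{BFJ15} S.~Boucksom, C.~Favre, M.~Jonsson. \emph{Solution to a non-Archimedean Monge--Amp\`ere equation}. J. Amer. Math. Soc. 28 (2015).
\bibitem[BFJ16]{BFJ16} S.~Boucksom, C.~Favre, M.~Jonsson. \emph{Singular semipositive metrics in non-Archimedean geometry}. J. Algebraic Geom. 25 (2016).
\bibitem[BGM]{BGM} S.~Boucksom, W.~Gubler, F.~Martin. \emph{Differentiability of relative volumes over an arbitrary non-Archimedean field}. Int. Math. Res. Not. (2022).
\bibitem[BJ17]{BJ17} S.~Boucksom, M.~Jonsson. \emph{Tropical and non-Archimedean limits of degenerating families of volume forms}. J. \'Ec. polytech. Math. 4 (2017).
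\bibitem[BJ22]{BJ22} S.~Boucksom, M.~Jonsson. \emph{Global pluripotential theory over a trivially valued field}. Ann. Fac. Sci. Toulouse Math. 31 (2022).
\bibitem[BFN]{BFN} A.~Braverman, M.~Finkelberg, H.~Nakajima. \emph{Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, II}. Adv. Theor. Math. Phys. 22 (2018).
\bibitem[Bud]{Bud} N.~Budur. \emph{Loops and mirrors}. arXiv:2611.14110.
\bibitem[Caf]{Caf} L.~Caffarelli. \emph{A localization property of viscosity solutions to the Monge--Amp\`ere equation and their strict convexity}, and \emph{Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation}. Ann. of Math. 131 (1990).
\bibitem[CMMM]{CMMM} M.-W.~Cheung, T.~Magee, T.~Mandel, G.~Muller. \emph{Valuative independence and cluster theta reciprocity}. arXiv:2505.09585.
\bibitem[Del]{Del} P.~Deligne. \emph{Th\'eorie de Hodge, II}. Publ. Math. IH\'ES 40 (1971).
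\bibitem[DL]{DL} J.~Denef, F.~Loeser. \emph{Germs of arcs on singular algebraic varieties and motivic integration}. Invent. Math. 135 (1999).
\bibitem[GHK]{GHK} M.~Gross, P.~Hacking, S.~Keel. \emph{Mirror symmetry for log Calabi--Yau surfaces I}. Publ. Math. IH\'ES 122 (2015).
\bibitem[GHKK]{GHKK} M.~Gross, P.~Hacking, S.~Keel, M.~Kontsevich. \emph{Canonical bases for cluster algebras}. J. Amer. Math. Soc. 31 (2018).
\bibitem[GS]{GS} M.~Gross, B.~Siebert. \emph{Intrinsic mirror symmetry}. arXiv:1909.07649.
\bibitem[GW]{GW} M.~Gross, P.~M.~H.~Wilson. \emph{Large complex structure limits of K3 surfaces}. J. Differential Geom. 55 (2000).
\bibitem[Hit]{Hit} N.~Hitchin. \emph{The moduli space of special Lagrangian submanifolds}. Ann. Scuola Norm. Sup. Pisa 25 (1997).
\bibitem[HJMM]{HJMM} J.~Hultgren, M.~Jonsson, E.~Mazzon, N.~McCleerey. \emph{Tropical and non-Archimedean Monge--Amp\`ere equations for a class of Calabi--Yau hypersurfaces}. Adv. Math. 439 (2024).
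\bibitem[HK]{HK} J.~Hultgren, S.~Khalid. \emph{Valuatively independent bases for the Fermat family of cubic curves}. arXiv:2604.16296.
\bibitem[KK]{KK} K.~Kaveh, A.~Khovanskii. \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}. Ann. of Math. 176 (2012).
\bibitem[KWY]{KWY} S.~Keel, L.~White, T.~Y.~Yu. \emph{Log Calabi--Yau mirror symmetry and non-archimedean disks}. arXiv:2411.04067.
\bibitem[KY]{KY} S.~Keel, T.~Y.~Yu. \emph{The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus}. Ann. of Math. 198 (2023).
\bibitem[Kol13]{Kol13} J.~Koll\'ar. \emph{Singularities of the minimal model program}. Cambridge Univ. Press, 2013.
\bibitem[Kol23]{Kol23} J.~Koll\'ar. \emph{Families of varieties of general type}. Cambridge Univ. Press, 2023.
\bibitem[KoKo]{KoKo} J.~Koll\'ar, S.~Kov\'acs. \emph{Log canonical singularities are Du Bois}. J. Amer. Math. Soc. 23 (2010).
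\bibitem[KX]{KX} J.~Koll\'ar, C.~Xu. \emph{The dual complex of Calabi--Yau pairs}. Invent. Math. 205 (2016).
\bibitem[KS01]{KS01} M.~Kontsevich, Y.~Soibelman. \emph{Homological mirror symmetry and torus fibrations}. In: Symplectic geometry and mirror symmetry, World Scientific, 2001.
\bibitem[KS06]{KS06} M.~Kontsevich, Y.~Soibelman. \emph{Affine structures and non-Archimedean analytic spaces}. In: The unity of mathematics, Birkh\"auser, 2006.
\bibitem[Li23]{Li23} Y.~Li. \emph{Metric SYZ conjecture and non-Archimedean geometry}. Duke Math. J. 172 (2023).
\bibitem[Li25]{Li25} Y.~Li. \emph{Degeneration of Calabi--Yau metrics and canonical basis}. Preprint, 2025.
\bibitem[Li26]{Li26} Y.~Li. \emph{Valuative independence and metric SYZ conjecture}. arXiv:2605.00516.
\bibitem[NX]{NX} J.~Nicaise, C.~Xu. \emph{The essential skeleton of a degeneration of algebraic varieties}. Amer. J. Math. 138 (2016).
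\bibitem[NXY]{NXY} J.~Nicaise, C.~Xu, T.~Y.~Yu. \emph{The non-archimedean SYZ fibration}. Compos. Math. 155 (2019).
\bibitem[Sta]{Sta} R.~Stanley. \emph{Combinatorics and commutative algebra}, 2nd ed. Birkh\"auser, 1996.
\bibitem[SYZ]{SYZ} A.~Strominger, S.-T.~Yau, E.~Zaslow. \emph{Mirror symmetry is $T$-duality}. Nuclear Phys. B 479 (1996).
\bibitem[Vil]{Vil} C.~Villani. \emph{Optimal transport: old and new}. Springer, 2009.
\bibitem[YZ]{YZ} X.~Yuan, S.-W.~Zhang. \emph{The arithmetic Hodge index theorem for adelic line bundles}. Math. Ann. 367 (2017).
\end{thebibliography}

\end{document}
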